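\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{problem}{Problem}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Functorial Lifts of Generic Representations of Metaplectic Covers of Classical Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split symplectic or special orthogonal group of rank at least two over a number field, and let $G^{(n)}$ be its metaplectic cover of degree $n\ge 3$. We prove that every generic genuine cuspidal representation of $G^{(n)}$ has a weak functorial lift to a general linear group. No local condition is imposed on the representation. The main local step is the evaluation at the identity of certain unramified Whittaker functions, whose zeros come from non-generic Theta representations.
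\end{abstract}

\maketitle

\section{introduction}\label{intro}

Let $F$ be a number field with ring of adeles $\A$, and let $G$ be one of the split groups $Sp_{2r}$, $SO_{2r+1}$ or $SO_{2r}$, with maximal unipotent subgroup $U$. A cuspidal representation $\tau$ of $G(\A)$ is generic if
\begin{equation}\label{whit}
\int_{U(F)\backslash U(\A)}\varphi(u)\psi_U^{-1}(u)\,du
\end{equation}
is nonzero for some $\varphi\in\tau$ and some nondegenerate character $\psi_U$. Cogdell, Kim, Piatetski-Shapiro and Shahidi \cite{C-K-PS-S} proved that such a $\tau$ lifts to a general linear group. They apply a converse theorem to $L$-functions which are controlled by Whittaker coefficients of Eisenstein series. This rests on the uniqueness of local Whittaker models.

Now suppose that $F$ contains the group $\mu_n$ of $n$-th roots of unity, and let $G^{(n)}$ be the $n$-fold cover of $G$ described in Section \ref{basic}. Whittaker models are no longer unique. Still, an unramified genuine representation has a Satake parameter in a dual group \cite{Mc}, \cite{We}. This group is $SO_{2r+1}(\C)$ if $G=Sp_{2r}$ and $n$ is odd, or if $G=SO_{2r+1}$ and $4\mid n$. We call this the odd case, and we set $k=2r+1$. Otherwise we set $k=2r$, and the dual group is $SO_{2r}(\C)$ for $G=SO_{2r}$ and $Sp_{2r}(\C)$ for the other two types. In all cases it lies in $GL_k(\C)$. Functoriality for covering groups predicts a positive answer to the following

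\begin{problem}\label{prob}
Let $\tau$ be a generic genuine cuspidal representation of $G^{(n)}(\A)$. Is there an automorphic representation of the linear group $GL_k(\A)$ with the same Satake parameters as $\tau$ at almost all places?
\end{problem}

For the double cover of $Sp_{2r}$ the answer is given by the theta correspondence, see \cite{G-I}. In rank one the Problem is a form of the Shimura correspondence \cite{F}. For covers of general linear groups, lifts were constructed by Flicker and Kazhdan under local conditions \cite{F-K1}, \cite{F-K2}, and by Mezo under a condition on $n$ \cite{Me}.

For higher covers of classical groups, Gao \cite{Gao2} obtained the meromorphic continuation of the $L$-functions which occur in constant terms. Kaplan \cite{Ka} extended the doubling method to covers of $Sp_{2r}$, using inducing data whose construction depends on conjectures. The theta lifts of \cite{B-F-G} and \cite{F-G2} go from one covering group to another. For $n\ge3$ and $r\ge 2$ we know of no published case of Problem \ref{prob}, apart from what low rank isogenies give. We prove

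\begin{theorem}\label{th1}
Let $n\ge 3$ and $r\ge 2$, and let $F$ be a number field containing $\mu_n$. If $G$ is orthogonal and $n\equiv 2 \pmod 4$, assume that $\sqrt{-1}\in F$. Let $\tau$ be an irreducible generic genuine cuspidal representation of $G^{(n)}(\A)$. Then there is an irreducible automorphic representation $\Pi$ of $GL_k(\A)$ such that $\Pi_v$ and $\tau_v$ have the same Satake parameter for almost all $v$.
\end{theorem}

The assumption on $\sqrt{-1}$ is needed to define the parameters in the dual group. It follows from the Theorem that for every cuspidal representation $\sigma$ of a linear group $GL_l(\A)$, the partial $L$-function of $\tau\times\sigma$ is meromorphic, has finitely many poles, and can be completed so as to satisfy the usual functional equation. The same holds for $\tau\times\tau'$, where $\tau'$ is a second representation as in the Theorem, possibly on a cover of another degree.

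Our starting point is the paper \cite{G} of Ginzburg, which asks when an unramified representation of a cover is not generic. He uses three facts. The value of an unramified Whittaker function at the identity is a short sum. It vanishes when the parameters contain those of a non-generic Theta representation. Intertwining operators move the parameters from one position to another. In \cite{G} the value is used to locate the zeros, whereas we use the zeros to find the value.

Put $d=n/\gcd(n,2)$. We induce from $m$ Theta representations of $GL_d^{(n)}$, together with an arbitrary unramified representation of $G^{(n)}$. There are many Whittaker functions. Nevertheless, we show in Sections \ref{gl} and \ref{cl} that at the identity induction multiplies all of them by one and the same Euler factor.

Friedberg and Ginzburg \cite{F-G2} suggested that the Langlands--Shahidi method should extend to covers if one induces from the distinguished representations conjectured by Suzuki \cite{Su}. The computation above makes this work. In Section \ref{cusp} we construct such a representation from every cuspidal $\sigma$ on $GL_{k-1}$ which has suitable supercuspidal components, using the local results of Flicker and Kazhdan and a simple trace formula. In Section \ref{prth} we prove a functional equation for $\tau\times\sigma$, and a converse theorem which needs only these twists. Thus all the local conditions of the simple trace formula fall on $\sigma$, and none on $\tau$.

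We do not treat non-generic $\tau$. We also do not describe the ramified components of $\Pi$, or the image of the lift.

\section{Basic Definitions and Notations}\label{basic}

Since $n\ge3$, all archimedean places of $F$ are complex, and $d\ge 2$. Fix an embedding $\mu_n\subset\C^*$ and a nontrivial character $\psi$ of $F\backslash\A$. Representations of covers are genuine, induction is normalized, and cuspidal representations are unitary.

Let $G_l$ be the group of rank $l$ of the same type as $G$, defined by an antidiagonal form, with diagonal torus $T$. Its cover $G_l^{(n)}$ is the restriction of Matsumoto's $n$-fold cover of the ambient special linear group. It splits canonically over rational points, over unipotent subgroups, at complex places, and over $K_v=G_l(\mathcal O_v)$ for $v\nmid 2n$. The inverse images of the two factors of a Levi subgroup $GL_a\times G_{l-a}$ commute, and we denote the first by $GL_a^{(n)}$. We write $\pi_1\times\pi_2$ and $\pi_1\rtimes\pi$ for parabolic induction to $GL_a^{(n)}$ and to $G_l^{(n)}$.

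For a root $\alpha$, let $h_\alpha(a)$ be Steinberg's lift of $\alpha^\vee(a)$. Let $h_j(a)$ be Steinberg's lift, in the special linear group, of the diagonal matrix with $a$ in the $j$-th place and $a^{-1}$ in the opposite place. The $h_j$ commute for distinct $j$, and the commutator of $h_j(a)$ and $h_j(b)$ is $(a,b)_n^{\pm2}$. So the center of $T^{(n)}$ is generated by $\mu_n$ and the elements $h_j(a^d)$.

We define a function $\beta$ on the ideles. If $n\equiv 2\pmod 4$, it is the Weil factor $\gamma_\psi$. If $G$ is odd orthogonal and $4\mid n$, it is the quadratic character given by $h_{e_j}(a^{d/2})=\beta(a)h_j(a^d)$. Otherwise $\beta=1$. A genuine character $\chi$ of the center of $T^{(n)}(F_v)$ then gives characters
$$\chi_j(a)=\beta(a)\chi(h_j(a^d))$$
of $F_v^*$, on which the Weyl group $W$ acts by permutations and inversions. For orthogonal groups this uses $(-1,a^d)_n=1$, which holds by our assumption on $F$. The choice of $\beta$ is the choice of a distinguished character in the sense of \cite{G-G}.

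If $\chi$ is unramified, we call $y_j=\chi_j(\varpi)$ the parameters of the corresponding principal series and of its unramified constituent. Here $\varpi$ is a uniformizer, and $q=|\varpi|^{-1}$. The Satake parameter has the eigenvalues $y_j^{\pm1}$, together with $1$ in the odd case. By the Gindikin--Karpelevich formula \cite{Mc}, \cite{Gao2}, a standard intertwining operator multiplies the unramified vector by
\begin{equation}\label{gk}
\prod_\alpha\frac{1-q^{-1}X_\alpha}{1-X_\alpha},
\end{equation}
the product being over the positive roots which are made negative. Here $X_{e_i\pm e_j}=y_iy_j^{\pm1}$. If $\alpha$ is proportional to $e_j$, then $X_\alpha=y_j$ in the odd case, and $X_\alpha=y_j^2$ otherwise.

We pin the groups $G_l$ in the standard way, except that the last simple root vector is multiplied by a fixed $a_0\in F^*$. The pinning and $\psi$ define $\psi_U$, and we choose $a_0$ so that \eqref{whit} is not zero on $\tau$. Weyl elements are represented by their Tits representatives. A finite place is called good if it does not divide $2n$, if $a_0$ is a unit there, and if $\psi$ and $\beta$ are unramified there.

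Let $v$ be finite. Let $P=MV$ be a standard parabolic subgroup of $GL_l$ or $G_l$, and let $\pi$ be a smooth representation of $M^{(n)}(F_v)$. We write $\pi_\psi$ for its twisted Jacquet module with respect to $(U\cap M,\psi_U)$, and $[\xi]$ for the image of a vector $\xi$ in it. Let $w$ be the shortest Weyl element such that $PwU$ is open. Let $V'$ be the unipotent radical of the standard parabolic subgroup with Levi part $w^{-1}Mw$. For $f$ in the induced representation, put
$$J(f)=\int_{V'}[f(wu)]\psi_U^{-1}(u)\,du\in\pi_\psi .$$
This integral stabilizes on large compact subgroups, and it is polynomial in the unramified twists of $\pi$. It is compatible with induction in stages, and it identifies the twisted Jacquet module of the induced representation with $\pi_\psi$. See \cite{C-S} and \cite{B}.

From here to the end of Section \ref{cl} we work at a good place. The letter $\phi$ denotes the unramified vector of the representation at hand. In an induced representation it is normalized by $\phi(1)=\phi$. Let $\rho$ be half the sum of the positive coroots, and fix lifts of the elements $\varpi^\lambda$ of $T$.

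\begin{proposition}\label{prop1}
There are constants $c_\lambda$, independent of $\pi$, such that
$$J(\phi)=\sum_\lambda c_\lambda[\pi(\varpi^\lambda)\phi].$$
If $c_\lambda\ne0$, then $\lambda+w\rho$ lies in the convex hull of $W\rho$. We have $c_0=1$, and modulo the coroots of $M$ every other $\lambda$ which occurs is a nonzero sum of coroots of $V$.
\end{proposition}

\begin{proof}
Let $K'=\varpi^{-\rho}K\varpi^{\rho}$, where we conjugate by an element of the adjoint group. Let $\mathcal I\subset K'$ be the inverse image of the upper unipotent group over the residue field. Then $\mathcal I=(U\cap K')\mathcal I^-$, where $\mathcal I^-$ is lower triangular and lies in $K$. The cover splits uniquely over $\mathcal I$, and $\psi_U$ extends to a character of $\mathcal I$ trivial on $\mathcal I^-$. Hence
$$f=\int_{U\cap K'}\psi_U^{-1}(u)\,u\phi\,du$$
transforms under $\mathcal I$ by this character.

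The double cosets $Px\mathcal I$ are represented by Weyl elements. If $Px\mathcal I\ne Pw\mathcal I$, then $x^{-1}Vx$ contains a simple root subgroup, and $\psi_U$ is nontrivial on its intersection with $\mathcal I$. Thus $f(x)=0$. So $f$ is supported on $Pw\mathcal I=Pw(V'\cap K')$, and $J(f)=\mathrm{vol}(V'\cap K')[f(w)]$. Since also $J(f)=\mathrm{vol}(U\cap K')J(\phi)$, we get
$$J(\phi)=\int_{V'\cap K'}[\phi(wu)]\psi_U^{-1}(u)\,du .$$
If $wu\in U\varpi^\lambda K$, the integrand is $[\pi(\varpi^\lambda)\phi]$ times a scalar independent of $\pi$. We have $wu\in\varpi^{-w\rho}K\varpi^\rho K$, and $K\varpi^\rho K$ meets $U\varpi^\mu K$ only for $\mu$ in the convex hull of $W\rho$. This gives the bound on $\lambda$. The last assertion is the standard property of the Iwasawa decomposition of $wuw^{-1}$, the term $\lambda=0$ coming from $u\in K$.
\end{proof}

The twisted Jacquet functor is exact. So a linear relation among the vectors $[\pi(\varpi^\lambda)\phi]$ remains true in the subrepresentation generated by $\phi$, and hence in the unramified constituent of $\pi$. We use this without comment.

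\section{The Group $GL_N$}\label{gl}

Let $\langle y\rangle$ be the irreducible unramified representation of $GL_1^{(n)}$ with parameter $y$. It has dimension $d$. The Theta representation $\Theta_l(x)$ of $GL_l^{(n)}$ is the subrepresentation of
$$\langle xq^{(l-1)/2}\rangle\times\langle xq^{(l-3)/2}\rangle\times\cdots\times\langle xq^{(1-l)/2}\rangle$$
generated by $\phi$. By \cite{K-P1}, and \cite{Gao1} for the present cover, it is irreducible and
\begin{equation}\label{theta}
\dim\Theta_d(x)_\psi=1,\qquad \Theta_{d+1}(x)_\psi=0 .
\end{equation}
Let $N=dm$. For $x=(x_1,\dots,x_m)$ and $y=(y_1,\dots,y_l)$ put
$$I(x)=\Theta_d(x_1)\times\cdots\times\Theta_d(x_m),\qquad
P(x,y)=\prod_{i,j}\bigl(1-q^{-(d+1)/2}x_iy_j\bigr).$$
Thus $I(x)$ is a representation of $GL_N^{(n)}$ with $\dim I(x)_\psi=1$. These representations were introduced by Suzuki \cite{Su}, and formulas of the following kind go back to his work.

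\begin{proposition}\label{prop2}
{\rm (a)} Let $\pi=\langle y_1\rangle\times\cdots\times\langle y_l\rangle$. On $I(x)\times\pi$ we have $J(\phi)=P(x,y^{-1})[\phi]$, and on $\pi\times I(x)$ we have $J(\phi)=P(x^{-1},y)[\phi]$.

{\rm (b)} If $|x_i/x_j|<q$ for all $i,j$, then $[\phi]$ spans $I(x)_\psi$.

{\rm (c)} Let $l=1$, and let $x,y$ be in general position. Consider the intertwining operator $I(x)\times\langle y\rangle\to\langle y\rangle\times I(x)$ which takes $\phi$ to $\phi$. If both twisted Jacquet modules are identified by $J$ with $I(x)_\psi\otimes\langle y\rangle$, it acts by the scalar $P(x^{-1},y)/P(x,y^{-1})$.
\end{proposition}

\begin{proof}
(a) We treat $I(x)\times\pi$, the other order being the same. By continuity we may assume that $x$ and $y$ are in general position. Twist $I(x)$ by $t^{\val\det}$, which replaces $x$ by $t^dx$. By Proposition \ref{prop1}, $J(\phi)$ is a vector valued polynomial in $t$ with constant term $[\phi]$. The exponent of $t$ in the term $\lambda$ is $\lambda_1+\cdots+\lambda_N$. This linear form equals $-Nl/2$ at $w\rho$, and is at most $Nl/2$ on $W\rho$. So the degree is at most $Nl$.

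Suppose that $t^dx_i=q^{(d+1)/2}y_j$. By intertwining operators inside $I(x)$ and inside $\pi$, which are isomorphisms, we move $\Theta_d(t^dx_i)$ to the last position and $\langle y_j\rangle$ to the first. The unramified vector of $\Theta_d(t^dx_i)\times\langle y_j\rangle$ generates a representation $\Theta_{d+1}$. Hence $\phi$ lies in a subrepresentation induced from a non-generic representation, and $J(\phi)=0$. This gives $dml=Nl$ distinct zeros, and the formula follows.

(b) Apply Proposition \ref{prop1} to the Borel subgroup of $GL_d$. Every $\lambda$ which occurs has $|\lambda_j|\le d-1$. So the terms with $\lambda\ne0$ transform under nontrivial characters of $T\cap K$, and they cannot cancel the term $\lambda=0$. Thus $[\phi]\neq0$ in $\Theta_d(x_i)_\psi$. This is the identity $W(e)=1$ of \cite[Proposition 1]{G}. Repeated use of (a) shows that on $I(x)$
$$J(\phi)=\prod_{i<j}\prod_{e=1}^d(1-q^{-e}x_i/x_j)\,[\phi]\ne0 .$$

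(c) The inverse image of the scalar matrices of $GL_{N+1}$ commutes with $U$ and with $w$. It therefore acts on both twisted Jacquet modules, and under $J$ this is its natural action on $I(x)_\psi\otimes\langle y\rangle$. This action is irreducible, because the first factor is a line. By Schur's Lemma the operator acts by a scalar, which we find by applying (a).
\end{proof}

\section{The Classical Groups}\label{cl}

Let $x$ be as in Proposition \ref{prop2}(b). On the representation $I(x)\rtimes1$ of $G_N^{(n)}$ we have $J(\phi)=u(x)[\phi]$ for some scalar $u(x)$, whose value we will not need. The group $SO_{2N}$ has two Siegel parabolic subgroups. They are exchanged by an element of $O_{2N}$ which preserves the pinning, so they give the same function $u$.

\begin{proposition}\label{prop3}
Let $\pi$ be the principal series of $G_r^{(n)}$ with parameters $y=(y_1,\dots,y_r)$. On $I(x)\rtimes\pi$ we have
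$$J(\phi)=u(x)P(x,y)P(x,y^{-1})[\phi].$$
\end{proposition}

\begin{proof}
By continuity we may fix $x$ in general position. We first show that the formula holds with some scalar $u_r(x)$, independent of $y$, in place of $u(x)$.

If $G\ne SO_{2r}$, let $\pi^+=\pi$, and let $\mathcal K$ be the set of dominant $\kappa\in\mathbb Z^r$ with $\kappa_j-\kappa_{j+1}<d$ for $j<r$ and $\kappa_r<d$. If $G=SO_{2r}$, let $\pi^+=\pi\oplus\pi'$, where $\pi'$ has $y_r^{-1}$ in place of $y_r$, and let $\phi\in\pi^+$ be the sum of the two unramified vectors. In this case let $\mathcal K$ be the set of dominant $\kappa$ with $\kappa_j-|\kappa_{j+1}|<d$ for $j<r$ and $-d<\kappa_r\le d$. In both cases $|\mathcal K|=\dim\pi^+_\psi$, this number being $d^r$ or $2d^r$.

Let $\mathcal S$ be the ring of symmetric polynomials in the $y_j+y_j^{-1}$. By degree we mean the degree in $y_1+y_1^{-1}$. In $\pi^+_\psi$ the vector $[\varpi^\nu\phi]$ is zero unless $\nu$ is dominant. We claim that
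\begin{equation}\label{hecke}
[\varpi^\nu\phi]=\sum_{\kappa\in\mathcal K}h_{\nu,\kappa}(y)[\varpi^\kappa\phi],\qquad h_{\nu,\kappa}\in\mathcal S,\quad d\deg h_{\nu,\kappa}\le\nu_1-\kappa_1 .
\end{equation}
If $\nu$ is dominant and not in $\mathcal K$, write $\nu=\nu'+d\mu$ with $\nu'$ dominant and $\mu=(1^j,0^{r-j})$, or, for $SO_{2r}$, possibly $\mu=(1^{r-1},-1)$. Take $j<r$ whenever possible. Let $T_\mu$ be the Hecke operator supported on $K\varpi^{d\mu}K$. Since $K\varpi^{d\mu}K\cap U\varpi^{d\mu}K=(U\cap K)\varpi^{d\mu}K$, the vector $[\varpi^{\nu'}T_\mu\phi]$ is a nonzero multiple of $[\varpi^\nu\phi]$ plus terms lower in the dominance order. Those have smaller Euclidean length, and first coordinate at most $\nu_1$. The eigenvalue of $T_\mu$ is an element of $\mathcal S$ of degree one, unless $G=SO_{2r}$ and $\mu=(1^{r-1},\pm1)$.

In that case we use the sum of the operators for the two signs, normalized so that its eigenvalue is in $\mathcal S$. This produces one more leading term, with last coordinate $\nu_r\mp2d$. It is shorter than $\nu$, except when $\nu_r=-d$, and then it lies in $\mathcal K$. So \eqref{hecke} follows by induction on the length.

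When the summands of $\pi^+$ are irreducible and distinct, $\phi$ generates $\pi^+$. Then the vectors $[\varpi^\kappa\phi]$, $\kappa\in\mathcal K$, span $\pi_\psi^+$, and so they form a basis.

Now apply Proposition \ref{prop1} to $I(x)\rtimes\pi^+$, and let $\nu$ consist of the last $r$ coordinates of $\lambda$. Coordinate number $N+1$ of $w\rho$ is $\rho_1-N$, and all coordinates on $W\rho$ are at most $\rho_1$. Hence $\nu_1\le N$. By \eqref{hecke} and Proposition \ref{prop2}(b),
$$J(\phi)=\sum_{\kappa\in\mathcal K}h_\kappa(y)\,[\phi]\otimes[\varpi^\kappa\phi],\qquad h_\kappa\in\mathcal S,\quad \deg h_\kappa\le m-\kappa_1/d .$$
If $y_1=q^{-(d+1)/2}x_i$, then $J(\phi)=0$ by \eqref{theta}, exactly as in the proof of Proposition \ref{prop2}. At a general point of this hyperplane the vectors $[\varpi^\kappa\phi]$ are independent, so each $h_\kappa$ vanishes on it. By symmetry, $h_\kappa$ is divisible by $P(x,y)P(x,y^{-1})$, which has degree $m$. Therefore $h_\kappa=0$ for $\kappa\ne0$, and $h_0=u_r(x)P(x,y)P(x,y^{-1})$.

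It remains to prove that $u_r(x)=u(x)$. Put $Y=\langle y_1\rangle\otimes\cdots\otimes\langle y_r\rangle$, and let $J_\pi(\phi)\in Y$ be the Jacquet integral for $\pi$ itself. Move $I(x)$ past the $\langle y_j\rangle$ one at a time. By Proposition \ref{prop2}(c) and induction in stages, on $\langle y_1\rangle\times\cdots\times\langle y_r\rangle\times I(x)\rtimes1$ we have
$$J(\phi)=u_r(x)P(x,y)P(x^{-1},y)\,J_\pi(\phi)\otimes[\phi]\in Y\otimes I(x)_\psi .$$
Realize $\langle y_j\rangle$ as the twist of $\langle1\rangle$ by $t_j^{\val}$, and let $t_1/t_2,\dots,t_{r-1}/t_r$ and $t_r$ tend to zero. By the last assertion of Proposition \ref{prop1}, the right side tends to $u_r(x)\,\phi\otimes[\phi]$. Compute the left side in stages, through the Levi subgroup $GL_1^r\times G_N$. By the same assertion, it tends to $u(x)\,\phi\otimes[\phi]$.
\end{proof}

\section{Distinguished Cuspidal Representations}\label{cusp}

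From now on $m=k-1$ and $N=dm$. Fix a finite set $S$ of finite places, such that every finite $v\notin S$ is good and $\tau_v$ is unramified. We take $S$ so large that \eqref{whit} is nonzero on a vector which is unramified outside $S$, and that every statement made below for almost all places holds outside $S$. We then add three more places $v_1,v_2,v_3$ to $S$, of residual characteristic greater than $N$. A subscript $S$ or $\infty$ denotes a product over $S$ or over the complex places.

For each $v\in S$ choose a unitary simple supercuspidal representation $\sigma_v^0$ of $GL_m(F_v)$, whose central character has order $q_v-1$ on the units. It is not isomorphic to any nontrivial unramified twist of itself. Let $X$ be the complex torus of unramified characters of $F_S^*$. Let $\mathcal T$ be the set of cuspidal representations $\sigma$ of $GL_m(\A)$ which are trivial on the central subgroup $\mathbb R_{>0}$, are unramified at all finite $v\notin S$, and satisfy $\sigma_S\cong\sigma_S^0\otimes\chi$ for some $\chi\in X$.

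Let $\sigma\in\mathcal T$, and let $x_v$ be the Satake parameter of $\sigma_v$. We say that a cuspidal representation $\Sigma$ of $GL_N^{(n)}(\A)$ belongs to $\sigma$ if $\Sigma_v$ is the unramified constituent of $I(x_v)$ for all finite $v\notin S$. Cuspidal representations of $GL_N^{(n)}$ are generic, and by \cite{J-S} the parameter $x_v$ satisfies the condition of Proposition \ref{prop2}(b). So $(\Sigma_v)_\psi$ is a line spanned by $[\phi]$. The next proof follows Piatetski-Shapiro \cite{PS}.

\begin{proposition}\label{prop4}
At most one irreducible space of cusp forms $\Sigma$ belongs to $\sigma$, and for it $\dim(\Sigma_S)_\psi=1$.
\end{proposition}

\begin{proof}
The Whittaker function of $\xi_S\otimes\xi_\infty\otimes\bigotimes_v\phi_v$ is a product $W_{\xi_S}W_{\xi_\infty}\prod_vW_v$. Here $W_v$ depends only on $x_v$, and $W_{\xi_S}$ is formed with one nonzero linear form $\ell_S$ on $(\Sigma_S)_\psi$. Let $Q$ be the mirabolic subgroup. By the Fourier expansion of cusp forms, the restrictions of $W_{\xi_S}$ and $W_{\xi_\infty}$ to $Q^{(n)}$ determine the cusp form on the elements with trivial components at $S$ and $\infty$. By weak approximation they determine it everywhere.

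The restriction of $\Sigma_S$ to $Q_S^{(n)}$ contains the representation compactly induced from the $\mu_nU$-module $(\Sigma_S)_\psi$, by the theory of derivatives \cite{K-P1}. If $\ell_S$ had a kernel, some nonzero $\xi_S$ would thus give the zero cusp form. So $\dim(\Sigma_S)_\psi=1$. It also follows that every smooth genuine Whittaker function on $Q_S^{(n)}$ with compact support modulo $U$ is the restriction of some $W_{\xi_S}$. The same holds at the complex places \cite{J2}. Hence two spaces which belong to $\sigma$ have a nonzero vector in common, and they are equal.
\end{proof}

Let $\omega(t)=t^a\bar t^{\,b}$ be a character of $\C^*$. There is a unique permutation $e\mapsto e'$ of $\{\frac{1-d}2,\dots,\frac{d-1}2\}$ such that $a+e-b-e'\in d\mathbb Z$ for all $e$. Let $\mu(\omega)$ be the set of $d$ characters $t^{(a+e)/d}\,\bar t^{\,(b+e')/d}$. Then $\mu(\omega\nu^d)=\nu\mu(\omega)$. The integers $(a+e-b-e')/d$ have sum $a-b$, and no two have opposite signs. Throughout, put
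$$z=ds-(d-1)/2 .$$
The multiplication formula for the Gamma function now gives
\begin{equation}\label{gauss}
\prod_{\mu\in\mu(\omega)}L(s,\mu)=c(\omega)d^{-z}L(z,\omega),\qquad
\prod_{\mu\in\mu(\omega)}\gamma(s,\mu,\psi)=\omega(d)|d|^{z-1/2}\gamma(z,\omega,\psi),
\end{equation}
with $c(\omega)\neq0$.

\begin{proposition}\label{prop5}
For every $\sigma\in\mathcal T$ there is a cuspidal representation $\Sigma$ which belongs to $\sigma$. It has the following properties.

{\rm (a)} If $v$ is complex and $\sigma_v=\omega_1\times\cdots\times\omega_m$, then $\Sigma_v$ is the principal series induced from the characters in $\mu(\omega_1),\dots,\mu(\omega_m)$.

{\rm (b)} There is a representation $\Sigma^0_S$, independent of $\sigma$, such that $\Sigma_S\cong\Sigma^0_S\otimes\eta$ for every $\eta\in X$ with $\sigma_S\cong\sigma_S^0\otimes\eta^d$.
\end{proposition}

\begin{proof}
Let $\overline{GL}_N$ be the cover of degree $d$ defined in \cite{K-P1} with $c=0$. We first explain how to pass from this group to ours. For a suitable embedding of $\mu_d$, the cocycle of $GL_N^{(n)}$ is the product of the cocycle of $\overline{GL}_N$ and the pullback by $\det$ of the cocycle of $GL_1^{(n)}$. See \cite[Section 2]{F-G1}. Fix an irreducible automorphic representation $\vartheta$ of $GL_1^{(n)}(\A)$ in which $h_1(a^d)$ acts by $\beta(a)^{-1}$.

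Let $\bar\pi$ be an irreducible unitary representation of $\overline{GL}_N(F_v)$. Since $d\mid N$, the commutator of a scalar $t$ with $g\in\overline{GL}_N(F_v)$ is $(t,\det g)_d^{\pm1}$. So the operators $\bar\pi(t)$ commute with each other, and they intertwine $\bar\pi$ with all its twists by characters of $F_v^*/F_v^{*d}$. The sum of these characters is $\vartheta_v\otimes\vartheta_v^\vee$. Hence the commutant of $\bar\pi\otimes\vartheta_v$ has dimension $[F_v^*:F_v^{*d}]$. It contains the operators $\bar\pi(t)\otimes\vartheta_v(t^{\pm1})$, for the appropriate sign, and these span a full matrix algebra of that dimension. Therefore $\bar\pi\otimes\vartheta_v$ is a multiple of one irreducible representation $\pi$. Since $\pi\otimes\vartheta_v^\vee$ is a multiple of $\bar\pi$, the map $\bar\pi\mapsto\pi$ is injective. It commutes with twists, it is the identity at complex places, and at almost all places it preserves unramified representations and their parameters.

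If $\bar\Sigma$ is cuspidal on $\overline{GL}_N(\A)$, the products of its vectors with those of $\vartheta\circ\det$ are cusp forms on $GL_N^{(n)}(\A)$. An irreducible summand $\Sigma$ of their span corresponds to $\bar\Sigma$ at every place. So it is enough to prove the Proposition for $\overline{GL}_N$. Moreover, by Proposition \ref{prop4}, all cuspidal $\bar\Sigma$ which belong to $\sigma$ are isomorphic.

We use the following results of \cite{K-P2} and \cite[\S\S3, 4, 12, 19, 26]{F-K1}, stated for $d\mid N$. The case of the unit element in (ii) is reduced there to the fundamental lemma proved in \cite{Wa}. For (iii) see also \cite{Z}. Let $D$ denote the Weyl discriminant.

\begin{enumerate}
\item[(i)] If $g^d$ is regular semisimple, it has a lift $g^*$ in $\overline{GL}_N(F_v)$ with the following properties. The map $g\mapsto g^*$ is continuous and commutes with conjugation. We have $(\zeta g)^*=g^*$ for $\zeta\in\mu_d$, and $g^*=(g^d,1)$ for diagonal $g$. For rational $g$, the product of the local lifts is the rational lift. Orbital integrals of anti-genuine functions vanish at regular elements which are not $d$-th powers. We say that $f$ and an anti-genuine $\bar f$ match if $|D(g)|^{1/2}O_g(f)=|D(g^d)|^{1/2}O_{g^*}(\bar f)$ for all $g$ as above.
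\item[(ii)] At almost all places, spherical functions with the same Satake transform match.
\item[(iii)] At almost all places, for every square integrable $\delta$ with central character trivial on $\mu_d$, there is a square integrable genuine $\bar\delta$ whose character satisfies $|D(g^d)|^{1/2}\chi_{\bar\delta}(g^*)=c|D(g)|^{1/2}\chi_\delta(g)$ for elliptic $g$, with $c\ne0$. If $\delta$ is the generalized Steinberg representation of length $d$ attached to a supercuspidal representation whose central character is faithful on $\mu_d$, then $\bar\delta$ is supercuspidal.
\end{enumerate}

Let $\Delta$ be the residual Speh representation of $GL_N(\A)$ built from $d$ copies of $\sigma$. At a finite $v\notin S$ it has the same parameters as $I(x_v)$. By \cite{M-W1} and \cite{J-S}, it is the only discrete representation with these parameters, and it occurs once. We now choose matching functions.

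At one place $v'\in\{v_1,v_2,v_3\}$ apply (iii) to $\sigma^0_{v'}$. Let $\bar f_{v'}$ be a matrix coefficient of $\bar\delta^\vee$ which is nonzero at $1$, and let $f_{v'}$ be a pseudo-coefficient of $\delta$, both cut off to $|\det|=1$. On that set their orbital integrals are multiples of the conjugate characters at elliptic elements, and are zero at the other regular elements. So they match after scaling. On the elliptic set the character of $\Delta_{v'}$ is that of an unramified twist of $\delta$, up to sign. Hence $\tr\Delta_{v'}(f_{v'})\ne0$.

At the other places of $S$ let $\bar f_v$ be any function with regular semisimple support, and at one of them, $v''$, let the support be elliptic. Since the $d$-th power map on a torus is proper, there is a matching $f_v$ supported where $g^d$ is regular, and with elliptic support if $v=v''$. We can arrange that $\tr\Delta_v(f_v)\ne0$. Indeed, take $\bar f_v$ concentrated near $g^*$, where $g$ is elliptic and the character of $\Delta_v$ is not zero at $g$. The $d$-th roots of $g^d$ form the set $\mu_dg$, and $\Delta_v$ is trivial on $\mu_d$.

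At a complex place let $\bar f_v$ be any $K$-finite test function. By \cite{C-D} there is a $K$-finite $f_v$ whose trace on the principal series induced from $\mu^d$ is the trace of $\bar f_v$ on the one induced from $\mu$, and whose trace on all other principal series is zero. By Fourier inversion on the torus, these functions match up to a constant. We have $\Delta_v=(\omega_1\circ\det)\times\cdots\times(\omega_m\circ\det)$. The character of $\omega\circ\det$ on $GL_d(\C)$ is the alternating sum, over all permutations $e\mapsto e'$, of the principal series induced from the characters $\omega(t)t^e\bar t^{\,e'}$. Exactly one of these is induced from $d$-th powers. So $\tr\Delta_v(f_v)$ is a fixed nonzero multiple of the trace of $\bar f_v$ on the principal series in (a).

At the remaining places take spherical functions as in (ii). The simple trace formula applies to $\bar f$, and its spectral side is the cuspidal trace \cite[\S18]{F-K1}. Since $f$ is cuspidal at two places and has regular elliptic support at $v''$, Arthur's simple trace formula \cite[\S7]{A} applies to $f$. Its spectral side is the trace on the discrete spectrum. Both geometric sides are sums over regular elliptic classes. An element of a number field containing $\mu_d$ which is everywhere locally a $d$-th power is a $d$-th power. So by (i) the map $g\mapsto g^d$, which is $d$ to one, identifies the geometric sides up to a positive constant. By linear independence of characters at the finite places outside $S$, we obtain
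\begin{equation}\label{trace}
\sum_{\bar\Sigma}\tr(\bar\Sigma_S\otimes\bar\Sigma_\infty)(\bar f_S\bar f_\infty)=c\,\tr(\Delta_S\otimes\Delta_\infty)(f_Sf_\infty),\qquad c\ne0 .
\end{equation}
The sum is over the cuspidal $\bar\Sigma$ which belong to $\sigma$.

The right side can be made nonzero, so $\bar\Sigma$ exists. Since all terms on the left are equal, we may vary one place at a time. We get $\tr\bar\Sigma_v(\bar f_v)=c_v\tr\Delta_v(f_v)$ with $c_v\ne0$. At a complex place this proves (a). At $v\in S$, choosing $v'$ and $v''$ different from $v$, we get this identity for all $\bar f_v$ with regular support. Characters are locally integrable \cite{L}, so the identity determines $\bar\Sigma_v$. Finally, if $f_v$ matches $\bar f_v$, then $\eta^d(\det)f_v$ matches $\eta(\det)\bar f_v$. This proves (b).
\end{proof}

\section{The proof of Theorem \ref{th1}}\label{prth}

For finite $v\notin S$, let $\Xi_v$ be the unramified principal series of $GL_k(F_v)$ with the Satake parameter of $\tau_v$. Since $\tau_v$ is unitary, the eigenvalues of this parameter are bounded by a fixed power of $q_v$. At a complex place, $\tau_v$ is generic, so it is an irreducible principal series, induced from characters $\nu_1,\dots,\nu_r$. Let $\Xi_v$ be induced from the characters $\nu_j^{\pm d}$, together with the trivial character in the odd case. We order the inducing characters as in the Langlands classification. All $\Xi_v$ have trivial central character. Put
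$$\Lambda(z,\sigma)=\prod_{v\notin S}L(z,\sigma_v\times\Xi_v),\qquad
\epsilon(z,\sigma)=\prod_{v\mid\infty}\epsilon(z,\sigma_v\times\Xi_v,\psi_v),$$
where the first product includes the complex places.

\begin{proposition}\label{prop6}
There are regular functions $A\ne0$ and $B$ on $X$ with the following property. Let $\sigma\in\mathcal T$, with $\sigma_S\cong\sigma_S^0\otimes\chi$, and put $\chi_z=\chi|\cdot|^{z-1/2}$. Then
\begin{equation}\label{fe}
A(\chi_z)\Lambda(z,\sigma)=B(\chi_z)\epsilon(z,\sigma)\Lambda(1-z,\sigma^\vee).
\end{equation}
Both sides are entire, and of finite order in vertical strips.
\end{proposition}

We prove this in the next two Subsections, where we may assume that $\mathcal T$ is not empty. In the last Subsection we deduce the Theorem.

\subsection{The functional equation}\label{func}

Let $\Sigma$ belong to $\sigma$. Consider the Eisenstein series on $G_{N+r}^{(n)}(\A)$ induced from $\Sigma|\det|^s\otimes\tau$, with intertwining operator $M(s)$. For its continuation and functional equation see \cite{M-W2}, which includes covering groups. With products over the finite $v\notin S$, put
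$$L_0(z,\sigma)=\prod_v\prod_{i,j}\frac1{(1-x_{v,i}y_{v,j}q_v^{-z})(1-x_{v,i}y_{v,j}^{-1}q_v^{-z})},\qquad
Y^{\pm}(s)=\prod_vu(q_v^{-ds}x_v^{\pm1}).$$

Take a section $f=f_S\otimes f_\infty\otimes\bigotimes_v\phi_v$. For $\re s$ large, only the open Bruhat cell contributes to the Whittaker coefficient of the Eisenstein series. It is obtained by applying the global Whittaker functional of $\Sigma\otimes\tau$ to the adelic Jacquet integral. By Proposition \ref{prop3}, each unramified local integral is a multiple of $[\phi_v]$. So, although the functional need not be factorizable, the coefficient at the identity equals
$$J_S(f_S)J_\infty(f_\infty)\,Y^+(s)\,L_0(z+d,\sigma)^{-1}.$$
Here $J_\infty$ is the usual Jacquet integral, and $J_S$ is $J$ followed by a nonzero linear form on $(\Sigma_S)_\psi\otimes(\tau_S)_\psi$. By Propositions \ref{prop4} and \ref{prop5}(b), this form is independent of $\sigma$ up to a scalar.

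In \eqref{gk}, the product over the roots $e_i\pm e_{N+j}$ telescopes. Thus $M(s)$ multiplies $\bigotimes_v\phi_v$ by
\begin{equation}\label{const}
C(s)\,L_0(z,\sigma)/L_0(z+d,\sigma),
\end{equation}
where $C(s)$ comes from the roots which involve only the first $N$ coordinates. The inducing data of $M(s)f$ have unramified components of the same kind, with $x_v^{-1}$ and $-s$ in place of $x_v$ and $s$. So the functional equation of the Eisenstein series gives
\begin{multline}\label{crude}
J_S(f_S)J_\infty(f_\infty)\,Y^+(s)\,L_0(1-z,\sigma^\vee)\\
=J_S(M_Sf_S)J_\infty(M_\infty f_\infty)\,C(s)\,Y^-(-s)\,L_0(z,\sigma).
\end{multline}
The Eisenstein series on $G_N^{(n)}(\A)$ induced from $\Sigma|\det|^s$ gives a second identity of this form. It has the same functions $Y^\pm$ and $C$, and it has $1$ in place of $L_0$. Its Whittaker coefficient and constant term show that $Y^\pm$ and $C$ are meromorphic. Then \eqref{const} shows that $L_0$ is meromorphic. We divide \eqref{crude} by the second identity, which removes $Y^\pm$ and $C$.

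Choose $\eta\in X$ with $\eta^d=\chi$, and put $\eta_s=\eta|\cdot|^{s-1/2}$, so that $\eta_s^d=\chi_z$. In both identities take $f_S$ supported on the open cell, with $f_S(wu)$ a fixed function of $u$, and with $J_S(f_S)\ne0$. Local intertwining operators are rational in the unramified twist \cite{L}. So the two quotients $J_S(M_Sf_S)/J_S(f_S)$ are rational functions $R(\eta_s)$ and $R_0(\eta_s)$, where $R$ and $R_0$ do not depend on $\sigma$. Their denominators are products of polynomials in one variable, and they are nonzero by \eqref{crude} and its analogue.

At a complex place the cover splits. There $J_v(f_v)/J_v(M_vf_v)$ is Shahidi's local coefficient, which is the product of the Tate gamma factors attached to the roots in the unipotent radical \cite{Sh}. After the division, only the characters $\mu\nu_j^{\pm1}$ with $\mu\in\mu(\omega_i)$ remain. Up to a constant independent of $\sigma$, we get
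$$R(\eta_s)L_0(z,\sigma)=R_0(\eta_s)L_0(1-z,\sigma^\vee)\prod_{v\mid\infty}\ \prod_{i,j,\pm}\ \prod_{\mu\in\mu(\omega_i\nu_j^{\pm d})}\gamma(s,\mu,\psi_v).$$

Now apply \eqref{gauss}. Let $\omega_\sigma$ be the central character of $\sigma$. The extra factor is the product over $v\mid\infty$ of $\omega_{\sigma,v}(d)^{2r}|d|_v^{2rm(z-1/2)}$. By the product formula it is a fixed constant times a monomial in $\chi_z$. In the odd case, multiply also by the functional equation of the standard $L$-function of $\sigma$, whose gamma factors at $S$ have the same form. Clearing denominators, we obtain \eqref{fe} with regular functions $A_1(\eta_s)$ and $B_1(\eta_s)$, where $A_1\ne0$. This holds for every $\eta$ with $\eta^d=\chi$. Multiply $A_1$ and $B_1$ by a monomial so that $A_1$ has a nonzero constant term, and sum over these $\eta$. This gives \eqref{fe}.

\subsection{Holomorphy and growth}\label{hol}

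The character $\omega_\sigma^2$ is ramified at $v_1$. Comparing the parameters $x_v$ and $x_v^{-1}$, we see that the Weyl conjugate of $\Sigma\otimes\tau$ is not a twist of it by a power of $|\det|$. As in \cite{Ki}, this excludes poles. Indeed, the cross terms in the Maass--Selberg relation \cite[IV.2]{M-W2} vanish. So for $\re s>0$ the squared norm of the truncated Eisenstein series is a positive multiple of
$$e^{c\re s}\|f\|^2-e^{-c\re s}\|M(s)f\|^2,$$
where $c$ depends on the truncation. Hence $M(s)f$ is holomorphic and bounded in vertical strips in $\re s>0$.

At $S$ take a section supported on the open cell, so that $M_Sf_S(1)$ is a nonzero constant vector. At a complex place take the minimal $K$-type. On it the intertwining operator is a nonzero constant times the product of the quotients $L(0,\cdot)/L(1,\cdot)$ of the Tate factors attached to the roots \cite{D}. Each such quotient is the reciprocal of a linear function of $s$. Let $\Lambda_0$ be $L_0$ times the factors $L(z,\omega_i\nu_j^{\pm d})$ at the complex places. From \eqref{gauss} and \eqref{const} we conclude that
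\begin{equation}\label{holo}
C(s)\,\Lambda_0(z,\sigma)/\Lambda_0(z+d,\sigma)
\end{equation}
is holomorphic and of polynomial growth in vertical strips in $\re s>0$.

We compute $C(s)$ from \eqref{gk}. Write $[a]$ for the $a$-dimensional irreducible representation of $SL_2$. The exterior square and the symmetric square of $x\otimes[d]$ both have the form $\bigoplus_{j=0}^{d-1}R_j(x)\otimes[2j+1]$, with each $R_j$ equal to $\wedge^2$ or $\mathrm{Sym}^2$. Hence, with $L^S$ denoting products over the finite places outside $S$,
$$C(s)=\prod_{j=0}^{d-1}\frac{L^S(2z+d-1-j,\sigma,R_j)}{L^S(2z+d+j,\sigma,R_j)},$$
multiplied in the odd case by $L^S(z,\sigma)/L^S(z+d,\sigma)$.

The argument just given, applied to the Eisenstein series on the linear groups $SO_{2m}$ and $SO_{2m+1}$ induced from $\sigma$, shows that $L^S(t,\sigma,\wedge^2)$ and $L^S(t,\sigma,\mathrm{Sym}^2)$ are holomorphic and of polynomial growth in vertical strips in $\re t>0$. Their product is $L^S(t,\sigma\times\sigma)$. It is entire of finite order, and has no zeros in $\re t\ge1$, by \cite{J-S} and \cite{Sh}. Also, $L(z,\sigma_\infty)/L(z+d,\sigma_\infty)$ is the reciprocal of a polynomial with no zeros in $\re z\ge1/2$. Therefore \eqref{holo} gives
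$$\Lambda(z,\sigma)/\Lambda(z+d,\sigma)=F_1(z)/F_2(z).$$
Here $F_1$ is holomorphic and of polynomial growth in vertical strips in $\re z>0$, and $F_2$ is entire of finite order with no zeros in $\re z\ge1/2$.

Starting from the region of absolute convergence, we find that $\Lambda(z,\sigma)$ is holomorphic in $\re z\ge1/2$. The same holds for $\sigma^\vee$, using the conjugate inducing data. So the two sides of \eqref{fe} are entire. Outside a union of discs of finite total radius we have $|F_2(z)|\ge\exp(-|z|^b)$ for some $b$. Together with the maximum principle, this gives finite order in vertical strips. Proposition \ref{prop6} is proved.

\subsection{The converse theorem}\label{conv}

We adapt the method of Cogdell and Piatetski-Shapiro \cite{C-PS}, including their use of congruence subgroups, to the family $\mathcal T$. All groups in this Subsection are linear. Let $Q$ be the mirabolic subgroup of $GL_k$, and embed $GL_m$ in its upper left corner. Let $U$ be the upper unipotent subgroup, and let $w_l$ be the antidiagonal permutation matrix of size $l$.

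For finite $v\notin S$, let $W_v$ be the normalized unramified Whittaker function of $\Xi_v$. Let $W_\infty$ be any smooth Whittaker function of $\Xi_\infty$. At all these places put $W'_v(g)=W_v(w_k{}^tg^{-1})$. Let $a$ and $b$ be the finitely supported functions on $\mathbb Z^S$ given by the coefficients of the Laurent polynomials $A$ and $\omega_{\sigma_S^0}(-1)^{k-1}B$. Fix a nonzero Whittaker function $W^0$ of $(\sigma^0_S)^\vee$. For $h\in GL_m(F_S)$ put
$$W_S(h)=a(\val\det h)W^0(h),\qquad W_S'(h)=b(-\val\det h)W^0(w_m{}^th^{-1}).$$
These functions have compact support modulo $U$. We extend them to $Q(F_S)$ using $\psi_U$ and $\psi_U^{-1}$ respectively. Let $W$ and $W'$ be the products over all places, and define
$$\Phi(g)=\sum_{\delta\in U(F)\backslash Q(F)}W(\delta g),\qquad
\Phi'(g)=\sum_{\delta\in U(F)\backslash Q(F)}W'(\delta\,{}^tg^{-1}).$$
The first function is defined when $g_S\in Q(F_S)$, and is left invariant under $Q(F)$. The second is defined when $g_S\in{}^tQ(F_S)$, and is left invariant under ${}^tQ(F)$. By the gauge estimates of \cite{C-PS}, both series converge and have moderate growth, and the Whittaker coefficient of $\Phi$ is $W$.

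We claim that $\Phi=\Phi'$ on $GL_m(\A)$. Let $\sigma\in\mathcal T$, and let $\varphi\in\sigma$ be factorizable and unramified outside $S$. Its $\psi^{-1}$-Whittaker function at $S$ is $\chi(\det h)W^1(h)$, where $W^1$ is a Whittaker function of $\sigma_S^0$. Since $\sigma_S^0$ has no unramified self-twists, it remains irreducible on the subgroup $\val\det=0$. So the integral of $W^0W^1$ modulo $U$ over this subgroup is a $GL_m(F_S)$-invariant pairing $\langle W^0,W^1\rangle$. The integral over each coset of the subgroup then has the same value. Unfolding, for $\re z$ large we get
$$\int_{GL_m(F)\backslash GL_m(\A)}\Phi(h)\varphi(h)|\det h|^{z-1/2}dh=\langle W^0,W^1\rangle\,\frac{\Psi_\infty(z)}{L(z,\sigma_\infty\times\Xi_\infty)}\,A(\chi_z)\Lambda(z,\sigma),$$
where $\Psi_\infty$ is the archimedean Rankin--Selberg integral. The quotient is entire and of finite order in strips \cite{J1}.

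The same integral with $\Phi'$ converges for $\re z$ very negative, and unfolds in the same way. By \eqref{fe} and the archimedean functional equation \cite{J1}, the two integrals continue to the same entire function. Here we use $\omega_{\sigma_\infty}(-1)=\omega_{\sigma_S^0}(-1)$. By the Phragm\'en--Lindel\"of principle this function is bounded in vertical strips. Mellin inversion shows that $\Phi-\Phi'$ has zero integral against $\varphi$ on each set $|\det h|=\mathrm{const}$.

On $GL_m(\A)$, the function $\Phi-\Phi'$ is unramified at the finite places outside $S$. At $S$ it generates a representation in the Bernstein component of $(\sigma_S^0)^\vee$. So it is cuspidal, and only members of $\mathcal T$ can pair with it nontrivially. This proves the claim. Since $W_\infty$ is arbitrary, we have
\begin{equation}\label{equal}
\Phi(g_\infty h)=\Phi'(g_\infty h),\qquad g_\infty\in GL_k(F_\infty),\quad h\in GL_m(\A_f).
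\end{equation}

Now fix a nonzero $K$-finite $W_\infty$. Let $K=K_S\prod_{v\notin S}GL_k(\mathcal O_v)$, where $K_S$ is a principal congruence subgroup so small that $W_S$ and $W_S'$ are right invariant under $Q\cap K_S$. Let $h\in GL_m(\A_f)$ be diagonal with $h_S=1$. By \eqref{equal}, the function $\Phi_h(g_\infty)=\Phi(g_\infty h)$ is left invariant under $Q(F)\cap hKh^{-1}$ and under ${}^tQ(F)\cap hKh^{-1}$. Let $\Gamma$ be the group generated by the elements of determinant one in these two groups.

For some nonzero ideal $\mathfrak q$, the group $\Gamma$ contains all elementary matrices of level $\mathfrak q$, and the congruence subgroup $SL_2(\mathfrak q)$ in the upper left corner. Since $k\ge3$, by \cite{T} it contains the normal subgroup $E_k(\mathfrak q^2)$ generated by the elementary matrices of level $\mathfrak q^2$. By \cite{B-M-S} we have $SL_k(\mathfrak q^2)=SL_2(\mathfrak q^2)E_k(\mathfrak q^2)$. Thus $\Gamma$ is a congruence subgroup, and it equals the intersection of $SL_k(F)$ with its closure in $SL_k(\A_f)$. This closure contains the intersections of $hKh^{-1}$ with the unipotent radicals of $Q$ and ${}^tQ$. They generate $h_vSL_k(\mathcal O_v)h_v^{-1}$ at each $v\notin S$, and at $S$ they generate an open subgroup independent of $h$.

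So after shrinking $K_S$, every $\Phi_h$ is invariant under $SL_k(F)\cap hKh^{-1}$. Using diagonal elements of $Q(F)$, we see that it is invariant under $GL_k(F)\cap hKh^{-1}$. By strong approximation, the double coset spaces $GL_k(F)\backslash GL_k(\A_f)/K$ and $Q(F)\backslash Q(\A_f)/(Q\cap K)$ are both identified by the determinant with the same ray class group. They are represented by elements $h$ as above. Therefore the $\Phi_h$ define a right $K$-invariant automorphic form $\varphi$ on $GL_k(\A)$, and
$$\varphi=\Phi\quad\text{on}\quad GL_k(F_\infty)Q(\A_f).$$

It remains to find the Hecke eigenvalues. Write $\varphi=\sum_\omega\varphi_\omega$, a finite sum over central characters. Let $\omega\ne1$, and choose a finite $v\notin S$ with $\omega(\varpi_v)\ne1$. Let $T_v$ be the Hecke operator of $\diag(\varpi_v,1,\dots,1)$, and let $\lambda$ be its eigenvalue on $W_v$. All its cosets are represented in $Q(F_v)$ except one. That one is represented by $\varpi_vg_v$, where $g_v=\diag(\varpi_v^{-1},\dots,\varpi_v^{-1},1)$. The function $\Phi$ is an eigenfunction of $T_v$, and is invariant under the scalar $\varpi_v$. Hence
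$$(T_v-\lambda)\varphi(g)=\varphi(g\varpi_vg_v)-\varphi(gg_v)$$
for $g\in GL_k(F_\infty)Q(\A_f)$, and then for all $g$ by strong approximation.

Taking the $\omega$-component, we see that $\varphi_\omega$ is fixed by $K_v$ and by $g_v^{-1}K_vg_v$. So it is fixed by $SL_k(F_v)$, hence by $SL_k(\A)$, and its Whittaker coefficient is zero. It follows that the Whittaker coefficient of $\varphi_1$ equals $W$ on $GL_k(F_\infty)Q(\A_f)$. For finite $v\notin S$ both functions are invariant under $K_v$ and under the center of $GL_k(F_v)$. So they agree whenever $g_S\in Q(F_S)$.

Since $A\ne0$, we have $W\neq 0$. Consider the finite dimensional module generated by $\varphi_1$ under the unramified Hecke algebra outside $S$. We have shown that it has a nonzero quotient on which this algebra acts through the parameters of the $\Xi_v$. It therefore contains an eigenvector with these eigenvalues. An irreducible quotient $\Pi$ of the automorphic representation generated by this vector has the Satake parameter of $\tau_v$ at every finite $v\notin S$. This completes the proof of Theorem \ref{th1}.

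\begin{thebibliography}{C-K-PS-S}

\bibitem[A]{A} Arthur, J. The invariant trace formula. II. Global theory. J. Amer. Math. Soc. 1 (1988), 501--554.

\bibitem[B]{B} Banks, W. Heredity of Whittaker models on the metaplectic group. Pacific J. Math. 185 (1998), 89--96.

\bibitem[B-F-G]{B-F-G} Bump, D.; Friedberg, S.; Ginzburg, D. Lifting automorphic representations on the double covers of orthogonal groups. Duke Math. J. 131 (2006), 363--396.

\bibitem[B-M-S]{B-M-S} Bass, H.; Milnor, J.; Serre, J.-P. Solution of the congruence subgroup problem for $SL_n$ $(n\ge3)$ and $Sp_{2n}$ $(n\ge2)$. Publ. Math. IH\'ES 33 (1967), 59--137.

\bibitem[C-D]{C-D} Clozel, L.; Delorme, P. Le th\'eor\`eme de Paley-Wiener invariant pour les groupes de Lie r\'eductifs. Invent. Math. 77 (1984), 427--453.

\bibitem[C-K-PS-S]{C-K-PS-S} Cogdell, J.; Kim, H.; Piatetski-Shapiro, I.; Shahidi, F. Functoriality for the classical groups. Publ. Math. IH\'ES 99 (2004), 163--233.

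\bibitem[C-PS]{C-PS} Cogdell, J.; Piatetski-Shapiro, I. Converse theorems for $GL_n$. Publ. Math. IH\'ES 79 (1994), 157--214.

\bibitem[C-S]{C-S} Casselman, W.; Shalika, J. The unramified principal series of $p$-adic groups. II. The Whittaker function. Compositio Math. 41 (1980), 207--231.

\bibitem[D]{D} Duflo, M. Repr\'esentations irr\'eductibles des groupes semi-simples complexes. Lecture Notes in Math. 497, 26--88, Springer, 1975.

\bibitem[F]{F} Flicker, Y. Automorphic forms on covering groups of $GL(2)$. Invent. Math. 57 (1980), 119--182.

\bibitem[F-G1]{F-G1} Friedberg, S.; Ginzburg, D. Theta functions on covers of symplectic groups. arXiv:1601.04970.

\bibitem[F-G2]{F-G2} Friedberg, S.; Ginzburg, D. Classical theta lifts for higher metaplectic covering groups. Geom. Funct. Anal. 30 (2020). arXiv:2006.09305.

\bibitem[F-K1]{F-K1} Flicker, Y.; Kazhdan, D. Metaplectic correspondence. Publ. Math. IH\'ES 64 (1986), 53--110.

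\bibitem[F-K2]{F-K2} Flicker, Y.; Kazhdan, D. A simple trace formula. J. Analyse Math. 50 (1988), 189--200.

\bibitem[G]{G} Ginzburg, D. Non-generic unramified representations in metaplectic covering groups. arXiv preprint, May 2017.

\bibitem[G-G]{G-G} Gan, W. T.; Gao, F. The Langlands-Weissman program for Brylinski-Deligne extensions. Ast\'erisque 398 (2018), 187--275.

\bibitem[G-I]{G-I} Gan, W. T.; Ichino, A. The Shimura-Waldspurger correspondence for $\mathrm{Mp}_{2n}$. Ann. of Math. 188 (2018), 965--1016.

\bibitem[Gao1]{Gao1} Gao, F. Distinguished theta representations for certain covering groups. Pacific J. Math. 290 (2017), 333--379.

\bibitem[Gao2]{Gao2} Gao, F. The Langlands-Shahidi $L$-functions for Brylinski-Deligne extensions. Amer. J. Math. 140 (2018), 83--137.

\bibitem[J1]{J1} Jacquet, H. Archimedean Rankin-Selberg integrals. Contemp. Math. 489 (2009), 57--172.

\bibitem[J2]{J2} Jacquet, H. Distinction by the quasi-split unitary group. Israel J. Math. 178 (2010), 269--324.

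\bibitem[J-S]{J-S} Jacquet, H.; Shalika, J. On Euler products and the classification of automorphic representations. I, II. Amer. J. Math. 103 (1981), 499--558, 777--815.

\bibitem[K-P1]{K-P1} Kazhdan, D.; Patterson, S. J. Metaplectic forms. Publ. Math. IH\'ES 59 (1984), 35--142.

\bibitem[K-P2]{K-P2} Kazhdan, D.; Patterson, S. J. Towards a generalized Shimura correspondence. Adv. Math. 60 (1986), 161--234.

\bibitem[Ka]{Ka} Kaplan, E. Doubling constructions and tensor product $L$-functions: coverings of the symplectic group. arXiv:1902.00880.

\bibitem[Ki]{Ki} Kim, H. Langlands-Shahidi method and poles of automorphic $L$-functions: application to exterior square $L$-functions. Canad. J. Math. 51 (1999), 835--849.

\bibitem[L]{L} Li, W.-W. La formule des traces pour les rev\^etements de groupes r\'eductifs connexes. II. Analyse harmonique locale. Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012), 787--859.

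\bibitem[M-W1]{M-W1} M\oe glin, C.; Waldspurger, J.-L. Le spectre r\'esiduel de $GL(n)$. Ann. Sci. \'Ec. Norm. Sup\'er. 22 (1989), 605--674.

\bibitem[M-W2]{M-W2} M\oe glin, C.; Waldspurger, J.-L. Spectral decomposition and Eisenstein series. Cambridge Tracts in Math. 113, 1995.

\bibitem[Mc]{Mc} McNamara, P. Principal series representations of metaplectic groups over local fields. Progr. Math. 300, 299--327, Birkh\"auser, 2012.

\bibitem[Me]{Me} Mezo, P. Comparisons of general linear groups and their metaplectic coverings II. Represent. Theory 5 (2001), 524--580.

\bibitem[PS]{PS} Piatetski-Shapiro, I. Multiplicity one theorems. Proc. Sympos. Pure Math. 33, Part 1 (1979), 209--212.

\bibitem[Sh]{Sh} Shahidi, F. Eisenstein series and automorphic $L$-functions. Amer. Math. Soc. Colloq. Publ. 58, 2010.

\bibitem[Su]{Su} Suzuki, T. Distinguished representations of metaplectic groups. Amer. J. Math. 120 (1998), 723--755.

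\bibitem[T]{T} Tits, J. Syst\`emes g\'en\'erateurs de groupes de congruence. C. R. Acad. Sci. Paris S\'er. A 283 (1976), 693--695.

\bibitem[Wa]{Wa} Waldspurger, J.-L. Sur les int\'egrales orbitales tordues pour les groupes lin\'eaires: un lemme fondamental. Canad. J. Math. 43 (1991), 852--896.

\bibitem[We]{We} Weissman, M. $L$-groups and parameters for covering groups. Ast\'erisque 398 (2018), 33--186.

\bibitem[Z]{Z} Zou, J. Local metaplectic correspondence and applications. arXiv:2209.05852.

\end{thebibliography}
\end{document}
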